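\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{The circumradius threshold in Borsuk's problem for simplices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Borsuk's problem concerns colourings of a set in which no diameter is monochromatic. A configuration that can take the place of the diameter in a counterexample, for any number of colours, is called diameter-Ramsey. Its circumradius is known to be at most $1/\sqrt2$ times its diameter.

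We show that every simplex below this threshold is diameter-Ramsey, and that the number of colours can be exponential in the dimension. The proof uses totally real number fields of bounded root discriminant.
\end{abstract}

\maketitle

\section{Introduction}

Borsuk~\cite{Bo} asked in 1933 whether every bounded subset of $\R^n$ of positive diameter splits into $n+1$ parts of smaller diameter. Let $f(n)$ be the least number of parts that always suffices. Every bounded set lies in a body of constant width with the same diameter, so $f(n)$ is at most the largest illumination number of such a body. This ties the question to Hadwiger's covering conjecture.

In Hadwiger's problem the exponential order is understood. The conjecture holds for cap bodies~\cite{AKP}, the bound $(2+o(1))^n$ holds for all convex bodies~\cite{Go}, and bodies of constant width can have exponential illumination numbers~\cite{ABP}. For Borsuk's problem, Schramm~\cite{Sc} and Bourgain and Lindenstrauss~\cite{BL} proved that $f(n)\le(\sqrt{3/2}+o(1))^n$. The lower bound of Kahn and Kalai~\cite{KK} and its refinements, most recently~\cite{AKKR}, have the form $C^{\sqrt n}$. Whether $f(n)$ is exponential is the first problem in the survey~\cite{Ka}.

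The goal of this paper is to find out which simplices a partition into exponentially many parts cannot avoid. Following Frankl, Pach, Reiher and R\"odl~\cite{FPRR}, call a finite set $P$ \emph{diameter-Ramsey} if for every number of colours there is a finite Euclidean set, \emph{of the same diameter as $P$}, each of whose colourings contains a monochromatic congruent copy of $P$. Without the condition on the diameter, every simplex has this property~\cite{FR90}. It was shown in~\cite{FPRR} that acute and right triangles, and simplices sufficiently close to regular, are diameter-Ramsey, and it was suggested there that no obtuse triangle is. Corsten and Frankl~\cite{CF} proved that a set of diameter $1$ and circumradius greater than $1/\sqrt2$ is not diameter-Ramsey. They conjectured that a simplex is diameter-Ramsey exactly when it contains its circumcentre.

We prove that $1/\sqrt2$ is the true threshold. By a simplex we mean an affinely independent set of at least two points.

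\begin{theorem}\label{thm:main}
Let $P$ be a simplex of diameter $1$ and circumradius less than $1/\sqrt2$. There is $c=c(P)>1$ such that for all sufficiently large $n$ there is a finite set $S\subset\R^n$ of diameter $1$ in which every subset with at least $c^{-n}|S|$ points contains a congruent copy of $P$.
\end{theorem}

The upper bound on $f(n)$ shows that the exponential rate is best possible apart from the value of $c$. Combining Theorem~\ref{thm:main} with~\cite{CF} and Jung's theorem gives the following.

\begin{corollary}\label{cor:ramsey}
A simplex of diameter $1$ is diameter-Ramsey if its circumradius is less than $1/\sqrt2$, and is not if its circumradius is greater than $1/\sqrt2$. In particular, every simplex containing its circumcentre is diameter-Ramsey, and so is every triangle whose largest angle is less than $135^\circ$.
\end{corollary}

Thus the condition conjectured in~\cite{CF} is sufficient but not necessary. Completing $S$ to a body of constant width gives a covering statement.

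\begin{corollary}\label{cor:width}
For $P$ and $c$ as in Theorem~\ref{thm:main} and all large $n$, there is a body of constant width $1$ in $\R^n$ such that in every covering of it by at most $c^n$ sets, one of the sets contains a congruent copy of $P$. The case of a segment gives $\ln f(n)=\Theta(n)$.
\end{corollary}

Let us describe the idea. In a set built as a product of many factors, a colouring can prescribe a few coordinates. The desired copies of $P$ must therefore be allowed to have vertices that coincide in a few factors. Pairs with no such coincidences are then too long. We repair this with extra coordinates, which shorten every pair unless the pair carries a proof that it is not too long. The proof is a solution of some polynomial equations over a number field, and it is tested separately in each real embedding. Since the norm of a nonzero algebraic integer is at least $1$, equations that hold approximately in half of the embeddings hold exactly. The main difficulty is that the proof must also account for coincidences among its own coordinates. Equation~\eqref{E1} below takes care of this.

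The use of number fields as error-correcting codes goes back to Lenstra~\cite{Le}. Their use here is inspired by the recent disproofs of the unit distance conjecture (see~\cite{Al}) and of the real sum-product conjecture~\cite{BSSZ}. Kalai~\cite{Ka} had proposed algebraic-geometry codes for Borsuk's problem, in a different way. Encoding a computation by locally tested equations is borrowed from the theory of probabilistically checkable proofs.

Section~\ref{sec:prel} contains the auxiliary results. The proofs carried by pairs are set up in Section~\ref{sec:cert}, and Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prel}

\subsection{The number fields.}

\begin{lemma}\label{lem:field}
There is an absolute constant $D_0$ such that for every $\nu\ge1$ there is a totally real Galois number field $F$ of degree $m=4^\nu$ and discriminant $\Delta\le D_0^m$ with the following property. Its Galois group $G$ can be identified with the grid $\{1,\dots,2^\nu\}^2$ so that the grid neighbours of each $g$ lie in $g\Gamma$, where $\Gamma\subset G$ contains the identity and $|\Gamma|\le D_0$.
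\end{lemma}

\begin{proof}
Take a real quadratic field in which at least eight primes ramify. By the Golod--Shafarevich theorem (see~\cite{Ro}), its maximal $2$-extension unramified at all finite and infinite places is infinite. This extension is totally real and Galois over $\mathbb Q$, and its Galois group is a finitely generated pro-$2$ group. So it has a Galois subfield $F_1$ of degree $2^\nu$ and bounded root discriminant, whose group $G_1$ has a bounded number of generators. Obtain $F_2$ and $G_2$ in the same way from a quadratic field of coprime discriminant. Then $F=F_1F_2$ has group $G_1\times G_2$ and bounded root discriminant.

The vertices of a finite connected graph can be listed so that consecutive ones are at distance at most three: traverse a spanning tree depth first, recording vertices of even depth at their first visit and the others at their last. Apply this to the Cayley graphs of $G_1$ and $G_2$. Let $\Gamma$ consist of the products of at most three generators and their inverses.
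\end{proof}

From now on $F\subset\R$ is one of these fields and $\cO$ is its ring of integers. We regard $x\in F$ as the function $x(g)=gx$ on $G$, so that $(\gamma x)(g)=x(g\gamma)$. Put $\|x\|=\max_g|x(g)|$. For a vector or matrix $v$ over $F$, $|v|^2\in F$ is the sum of the squares of its entries. We will often use that
\begin{equation}\label{eq:product}
\prod_{g\in G}|x(g)|\ge1\qquad\text{for }x\in\cO\setminus\{0\}.
\end{equation}
In particular, a half-open unit cube of $\R^G$ contains at most one point of $\cO$. Hence for $r\ge1$ at most $(3r)^m$ elements of $\cO$ satisfy $\|x\|\le r$.

\subsection{Approximation by algebraic integers.}

\begin{lemma}\label{lem:approx}
There is an absolute constant $D\ge2$ with the following properties.
\begin{enumerate}
\item[(i)] If $y\in\R^G$, $r\in(0,\infty)^G$ and $\prod_g r(g)\ge D^m$, then some $x\in\cO$ satisfies $|x(g)-y(g)|\le r(g)$ for all $g$.
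\item[(ii)] For every $\delta\in(0,1/8]$ there are periods $p_g\in[4\delta,8\delta]$ such that the set
\[
\cO_\delta=\{x\in\cO:\ \operatorname{dist}(x(g),p_g\Z)\le\delta/2\text{ for all }g\}
\]
contains, for every $y\in\R^G$, an element with $\|x-y\|\le D$.
\end{enumerate}
\end{lemma}

\begin{proof}
The nonzero points $\xi$ of the dual lattice $\cO^*$, the inverse different, satisfy $\prod_g|\xi(g)|\ge1/\Delta$. Put $\psi(t)=1/\max(1,|t|)$. We claim that for $\rho\in(0,\infty)^G$ and $\Pi=\Delta\prod_g\rho(g)$,
\begin{equation}\label{eq:dual}
\sum_{\xi\in\cO^*\setminus\{0\}}\ \prod_g\psi\bigl(\xi(g)/\rho(g)\bigr)^2\le16^m\max(\Pi,\sqrt\Pi).
\end{equation}
Indeed, a half-open cube of side $\Pi^{-1/m}$ contains at most one of the points $\xi/\rho$, and $\sum_{z\in\Z}\sup_{[z,z+1)}\psi^{3/2}<8$. If $\Pi\ge1$, each unit cube contains at most $2^m\Pi$ of these points, which gives~\eqref{eq:dual}. If $\Pi<1$, each unit cube contains at most one point, and $\prod\psi^2\le\sqrt\Pi\prod\psi^{3/2}$ at the nonzero points. This again gives~\eqref{eq:dual}.

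Let $\phi(t)=\max(0,1-|t|)$, so that $0\le\widehat\phi\le\psi^2$. For (i), apply Poisson summation to the function $\prod_g\phi((x(g)-y(g))/r(g))$. By~\eqref{eq:dual} with $\rho=1/r$, the nonzero frequencies contribute at most $16^m(D_0/D)^{m/2}$ times the main term. So the sum over $\cO$ is positive when $D>256D_0$.

For (ii), let $r\ge D_0+2$ be an absolute constant, put $\omega=1/(8\delta)$, and choose $\omega_g=1/p_g$ independently and uniformly in $[\omega,2\omega]$. Let $\chi(t)=\phi(16\operatorname{dist}(t,\Z))$, and apply Poisson summation to $\prod_gf_g(x(g))$, where
\[
f_g(t)=\phi\bigl((t-y(g))/r\bigr)\chi(\omega_gt).
\]
We have $\widehat f_g(0)\ge r/64$. Also, with absolute constants $C$ and uniformly in $y$,
\[
|\widehat f_g(t)|\le b_g(t):=Cr\sum_{z\in\Z}\psi(z)^2\psi\bigl(r(t-z\omega_g)\bigr)^2 .
\]
For $z\ne0$ the expectation of the last factor is at most $C/(r\omega|z|)$, and it is at most $4/(rt)^2$ when $|t|\ge4\omega|z|$. Summing over $z$ gives
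\[
\mathbb E\,b_g(t)\le Cr\bigl(\psi(rt)^2+(r\omega)^{-1}\psi(t/\omega)^2\bigr).
\]
Multiply over $g$ and expand according to the set $V\subset G$ on which the second summand is taken. Apply~\eqref{eq:dual} with $\rho=\omega$ on $V$ and $\rho=1/r$ elsewhere, so that $\Pi=\Delta r^{-m}(r\omega)^{|V|}$. We obtain
\[
\mathbb E\sum_{\xi\ne0}\prod_gb_g(\xi(g))\le(32Cr)^m(D_0/r)^{m/2}.
\]
This is less than $(r/64)^m$ if $r$ is large enough. So for some choice of the periods the Poisson sum is positive for every $y$, and (ii) holds with any $D\ge r$.
\end{proof}

We call the intervals $p_gz+[-\delta/2,\delta/2]$, $z\in\Z$, the \emph{cells} at $g$. Points of one cell differ by at most $\delta$, and points of different cells by at least $3\delta$. Applying (ii) in disjoint cubes shows that, for $r\ge3D$, at least $(r/3D)^m$ elements of $\cO_\delta$ satisfy $\|x\|\le r$.

\subsection{Sums of squares with small denominators.}
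The next proof is an adaptation of the descent of Cassels~\cite{Ca}.

\begin{lemma}\label{lem:squares}
There is an absolute constant $C_0$ such that for every totally nonnegative $a\in\cO$ there are $q\in F^4$ and $d\in\cO\setminus\{0\}$ with $|q|^2=a$, $dq\in\cO^4$ and $\|d\|\le C_0$.
\end{lemma}

\begin{proof}
By Siegel's theorem~\cite{Si}, $a$ is a sum of four squares in $F$. Among the solutions of $|q|^2=a$ choose one for which the ideal $\mathfrak d=\{x\in\cO:xq\in\cO^4\}$ has the least norm. By Minkowski's theorem there is a nonzero $(d,y)\in\cO\times\cO^4$ with $\|d\|\le C_0:=81D_0^{5/2}$ such that every entry of $e=dq-y$ has all conjugates in $[-1/3,1/3]$. By~\eqref{eq:product}, $d\ne0$.

Suppose that $e\ne0$, and let $q'=q-2\langle q,e\rangle e/|e|^2$. Then $|q'|^2=a$, and
\[
|e|^2=d^2a-2d\langle q,y\rangle+|y|^2,\qquad |e|^2q'=(|y|^2-d^2a)q+2(da-\langle q,y\rangle)y.
\]
So $|e|^2\mathfrak d$ is a nonzero integral ideal that clears the denominators of $q'$. Its norm is smaller than that of $\mathfrak d$, because all conjugates of $|e|^2$ are at most $4/9$. This is a contradiction, so $dq=y$.
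\end{proof}

\subsection{Counting on the grid.}
A \emph{local system} for some functions $G\to\{0,\dots,N\}$ consists of one condition for each $g\in G$, involving only their values on $g\Gamma$. The conditions may depend on $g$ arbitrarily.

\begin{lemma}\label{lem:count}
Let $N\ge3$ and let $t$ be an integer. There is a local system for a function $a$ and an absolutely bounded number of auxiliary functions, which can be satisfied for a given $a$ if and only if $\sum_ga(g)=t$.
\end{lemma}

\begin{proof}
We lay out an adder on the grid. The nodes of level $0$ are the grid points. For $1\le j\le\nu$, each dyadic square of side $2^j$ has one node of level $j$, placed at its point with both coordinates congruent to $2^{j-1}$ modulo $2^j$. Join the nodes of each level by wires into a path that snakes through their array row by row. Join each node of level less than $\nu$ to its parent by a wire that follows the row of the child and then the column of the parent. A row or column contains nodes of at most one positive level, and a wire to a parent stays inside the parent's square. So each grid edge carries a bounded number of wires.

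A node of level $0$ at $g$ receives $a(g)$, and any other node receives one number from each of its four children. The node adds to these the remainder received from its predecessor on the path, if there is one, and writes the total as $4q+r$ with $0\le r\le3$. It sends $q$ to its parent and $r$ to its successor. By induction $q\le N$.

The remainders at the ends of the paths are the lowest $\nu+1$ digits of $\sum a(g)$ in base $4$, and the quotient at the top node is $\lfloor4^{-\nu-1}\sum a(g)\rfloor$. We require these to equal the corresponding numbers for $t$. The auxiliary functions record the values on the wires.
\end{proof}

\subsection{Boxes in dense sets.}
We use the supersaturated form of the Frankl--R\"odl theorem~\cite{FR87} proved by Keevash and Long~\cite[Theorem~9 of the arXiv version]{KL}. In the binary case it gives, for each $\eta>0$, an $\eps>0$ such that the following holds. If $d\in(h/4,3h/4)$ is even, then every subset of $\{0,1\}^h$ of density greater than $2^{-\eps h}$ contains at least a $2^{-\eta h}$ fraction of all pairs at Hamming distance $d$.

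\begin{lemma}\label{lem:box}
For every $r$ there is $\eps_r>0$ such that, for large $h$ and any even $d_1,\dots,d_r\in(h/4,3h/4)$, every subset of $(\{0,1\}^h)^r$ of density at least $2^{-\eps_rh}$ contains a box $\prod_l\{c_l,c_l'\}$ with $c_l,c'_l$ at Hamming distance $d_l$.
\end{lemma}

\begin{proof}
Use induction on $r$. If the set has density $\mu$, then for at least a $\mu/2$ fraction of the values of the last $r-1$ factors its slice has density at least $\mu/2$. Let $\eta=\eps_{r-1}/2$ and let $\eps_r$ be small. Averaging gives a pair $c_1,c'_1$ at distance $d_1$ that lies in at least a $2^{-\eta h}\mu/2\ge2^{-\eps_{r-1}h}$ fraction of all slices. Apply the induction hypothesis to the set of these slices.
\end{proof}

\subsection{A symmetric model of the simplex.}
Let $P$ in Theorem~\ref{thm:main} have $k$ vertices. For a pair $p=\{i,j\}$ of vertices, let $\ell_p\le1$ be the squared distance between them. The following lemma is the only place where the circumradius is used.

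\begin{lemma}\label{lem:model}
There are $\beta\in(1,2]$, a negative integer power $\eta$ of $2$, a finite set $\Sigma$, a positive semidefinite kernel $\kappa:\Sigma^2\to[0,1]$ with unit diagonal, and a random tuple $(y_1,\dots,y_k)\in\Sigma^k$ with these properties. The $y_i$ are pairwise distinct and identically distributed. On an event of probability $1-\eta$,
\[
\kappa(y_i,y_j)=Q_p:=\frac{\beta}{1-\eta}(1-\ell_p)\qquad\text{for all }p=\{i,j\},
\]
and outside this event $\kappa(y_i,y_j)=0$ for all $i\ne j$.
\end{lemma}

\begin{proof}
Let the vertices $x_i$ lie on a sphere of radius $\rho<1/\sqrt2$ about the origin. The unit vectors $(\sqrt2x_i,\sqrt{1-2\rho^2})$ are linearly independent and have inner products $1-\ell_p$. So, for $\beta$ close to $1$ and small $\eta$, there are linearly independent unit vectors $v_1,\dots,v_k$ with inner products $Q_p\ge0$.

Let $\Sigma=[k]^b\times[k]$. Let $\kappa$ be the Gram kernel of the vectors $v_{a_1}\otimes\dots\otimes v_{a_b}\otimes e_s$, where the $e_s$ are orthonormal. We call $a\in[k]^b$ the word and $s$ the tag.

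For a tuple of the first kind, choose a word, a position and a tag uniformly at random, and obtain $y_i$ by writing the letter $i$ in that position. Then $\kappa(y_i,y_j)=Q_{\{i,j\}}$. The law $\pi_i$ of the word of $y_i$ has density $kn_i/b$ with respect to the uniform measure, where $n_i$ is the number of letters $i$. By the law of large numbers, the total mass of $\max_i\pi_i$ tends to $1$ as $b\to\infty$. So for large $b$ there is a probability measure $\pi$ with $\pi\ge(1-\eta)\pi_i$ for all $i$.

For a tuple of the second kind, draw the word of $y_i$ from $(\pi-(1-\eta)\pi_i)/\eta$, and let the tags be a uniformly random permutation of $[k]$. Take the first kind with probability $1-\eta$ and the second otherwise.
\end{proof}

\section{Certificates}\label{sec:cert}

From now on, a \emph{constant} depends only on $P$, and $C$ denotes constants that may change from line to line. We will choose a large integer $J$, then a small $\sigma>0$, and finally let $m$ be large. Put
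\[
\delta=\tfrac12\,2^{-2^{J-1}},\qquad\text{so that}\qquad 4\delta^2=2^{-2^J},
\]
and fix $\cO_\delta$. Let $h$ be a multiple of $4$ with $\sigma m/2\le h\le\sigma m$.

\subsection{Labels and balance.}
Let $\cU$ be the set of nonzero values of $\kappa$, and let $\cU^*=\cU\cup\{*\}$, where $*$ is a new symbol. For each $u\in\cU^*$ and each pair $\{i,j\}\subset[k]$, introduce three \emph{blocks of class $u$}, associated with the subsets $\{i\}$, $\{j\}$ and $\{i,j\}$. Let $r$ be the total number of blocks.

A \emph{label} is a pair $(a,c)$, where $a\in\Sigma^G$ and $c\in(\{0,1\}^h)^r$ has one binary word for each block. The set $\cL$ of labels has at most $C^m$ elements. We give it the product measure in which each $a(g)$ has the law of $y_1$ from Lemma~\ref{lem:model} and $c$ is uniform.

Write the binary words on a fixed set of $h$ elements of $G$, with zeros elsewhere. After numbering the symbols, we may regard $a$ and $c$ as functions $G\to\{0,\dots,N\}$, with a constant $N\ge r+4$.

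For two labels $(a,c)$ and $(a',c')$, let $n_u$, $u\in\cU$, be the number of $g$ with $\kappa(a(g),a'(g))=u$. Let $H_u$, $u\in\cU^*$, be the total Hamming distance between $c$ and $c'$ in the blocks of class $u$.

Now consider $k$ labels $(a_i,c_i)$ together with sets $U_p\subset G$, one for each pair $p=\{i,j\}$. Let $n_u(p)$ and $H_u(p)$ refer to the $i$th and $j$th labels, and put $n_*(p)=|\{g:g\Gamma\subset U_p\}|$. Let $t_u(p)=(1-\eta)m$ if $u=Q_p$, and $t_u(p)=0$ otherwise. We call these data \emph{balanced} if
\begin{equation}\label{eq:balance}
H_u(p)=(2k-3)h+4\bigl(n_u(p)-t_u(p)\bigr)\qquad\text{for all }u\in\cU^*\text{ and all }p.
\end{equation}

Each of these equations prescribes $H_u(p)+4(m-n_u(p))$. This is a sum over $g$ of numbers in $\{0,\dots,N\}$ determined by the data on $g\Gamma$. By Lemma~\ref{lem:count}, there is a local system for $a_i$, $c_i$, $1_{U_p}$ and a constant number of auxiliary functions, which can be satisfied exactly when the first three families describe balanced data. Fix this system.

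\subsection{The inequalities.}
Introduce one unknown in $F$ for each function in the local system. We call these unknowns \emph{discrete}. Those corresponding to $a_i,c_i,1_{U_p}$ are denoted by $\ba_i,\bc_i,\bu_p$. Introduce also unknowns $\lambda$ and $s_{p,0},\dots,s_{p,J}$. Let $w$ be the vector of all the unknowns.

Let $L\ge10D$ be a large integer constant. Consider the polynomials
\begin{gather}
L^{2N+1}-\prod_{v=0}^N(x-Lv)^2\qquad\text{for each discrete unknown }x,\label{P1}\\
\sum_b\zeta_b\prod_{(x,\gamma)}\ \prod_{v\ne b(x,\gamma)}(\gamma x-Lv)^2,\label{P2}\\
(2\bu_p-L)(1-2s_{p,0}),\qquad s_{p,l}\ \ (0\le l\le J),\qquad s_{p,l}^2-s_{p,l+1}\ \ (0\le l<J),\label{P3}\\
s_{p,J}-(\ba_i-\ba_j)^2,\qquad s_{p,J}-(\bc_i-\bc_j)^2,\qquad s_{p,J}^2-\lambda,\label{P4}
\end{gather}
where $p=\{i,j\}$ runs over all pairs. In~\eqref{P2}, $(x,\gamma)$ runs over the discrete unknowns and the elements of $\Gamma$, and $b$ runs over all assignments of values in $\{0,\dots,N\}$ to these pairs. The coefficient $\zeta_b\in\cO$ is chosen by Lemma~\ref{lem:approx}(i). We take $\zeta_b(g)$ within $D$ of $2D$ if $b$ satisfies the condition of the local system at $g$, and within $D$ of $-2D$ otherwise.

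There are at most $CJ$ unknowns and polynomials. The degrees and the conjugates of the coefficients are bounded by a constant. A \emph{certificate} is a vector $w$ over $F$ at which all these polynomials are totally nonnegative.

If~\eqref{P1} is nonnegative at $g$, then $x(g)$ is within $2^N\sqrt L$ of $Lv$ for some $v\in\{0,\dots,N\}$. We say that $x(g)$ \emph{rounds to} $v$. Conversely, \eqref{P1} is nonnegative when $x(g)$ is within $D$ of such a point and $L$ is large.

Suppose that all discrete unknowns can be rounded, and divide~\eqref{P2} by $L$ to the power of its degree. As $L\to\infty$, the term in which $b$ is the list of rounded values on $g\Gamma$ stays bounded away from zero at $g$, and the other terms tend to zero uniformly. We fix $L$ so large that~\eqref{P2} is nonnegative at $g$ exactly when the rounded values satisfy the condition at $g$.

\begin{lemma}\label{lem:sound}
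For any certificate, the rounded values of $\ba_i,\bc_i,\bu_p$ describe balanced data. Moreover, for $p=\{i,j\}$ and $g\in U_p$,
\[
|\ba_i(g)-\ba_j(g)|\le2\delta,\qquad|\bc_i(g)-\bc_j(g)|\le2\delta,\qquad\lambda(g)\le16\delta^4.
\]
\end{lemma}

\begin{proof}
The first statement was just shown. If $g\in U_p$, then~\eqref{P3} gives $0\le s_{p,0}(g)\le1/2$ and then $0\le s_{p,J}(g)\le2^{-2^J}=4\delta^2$. Now use~\eqref{P4}.
\end{proof}

\subsection{Good tuples.}
For each function $a:G\to\{0,\dots,N\}$, fix $E(a)\in\cO_\delta$ with $\|E(a)-La\|\le D$. Put $C_1=5(N+1)^2L^2$. A $k$-tuple of distinct labels $(a_i,c_i)$ is \emph{good} if there is a certificate $w$ such that:
\begin{itemize}
\item all entries of $w$ lie in $\cO$ and satisfy $\|\cdot\|\le C_1$;
\item $\ba_i=E(a_i)$, $\bc_i=E(c_i)$, and $\lambda=\lambda_0^2$ with $\lambda_0\in\cO\setminus\{0\}$;
\item for $p=\{i,j\}$, $\bu_p$ rounds to the indicator of the set of $g$ at which $E(a_i)$ and $E(a_j)$ lie in the same cell.
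\end{itemize}

\begin{proposition}\label{prop:good}
For all $J\ge2$ and $\sigma\in(0,1)$ there is $\eps\in(0,1)$ such that, for large $m$, every set $A\subset\cL$ of measure at least $\mu=e^{-\eps m}$ contains a good tuple.
\end{proposition}

\begin{proof}
Let $\theta>0$ be small in terms of $J$ and $\sigma$, and put $\eps=\theta^2/8$. For at least a $\mu/2$ fraction of the values of $c$, the slice $A_c=\{a:(a,c)\in A\}$ has measure at least $\mu/2$. We consider only these values.

Draw tuples $(y_1(g),\dots,y_k(g))$ as in Lemma~\ref{lem:model}, independently for $g\in G$. By the bounded differences inequality~\cite{McD}, the probability that $y_i$ is at Hamming distance more than $\theta m$ from $A_c$ is at most $2\mu^{-1}e^{-\theta^2m/2}=o(1)$. With probability $1-o(1)$, the event of Lemma~\ref{lem:model} occurs for a number of $g$ within $\theta m$ of $(1-\eta)m$. Fix an outcome with the latter property for which, for at least half of our values of $c$, every $y_i$ is within $\theta m$ of $A_c$.

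A Hamming ball of radius $\theta m$ has at most $(e|\Sigma|/\theta)^{\theta m}$ points. So there are $a_1,\dots,a_k$, with $a_i$ within $\theta m$ of $y_i$, that all belong to $A_c$ for a set of $c$ of density at least
\[
\tfrac\mu4(e|\Sigma|/\theta)^{-k\theta m}.
\]
Let $U_p$ be the set where $E(a_i)$ and $E(a_j)$ lie in the same cell, and put $U=\bigcup_pU_p$. The $y_i(g)$ are pairwise distinct, so $|U|\le k\theta m$ and the $a_i$ are distinct. Moreover, $|n_u(p)-t_u(p)|\le3k\theta m$ for all $u\in\cU^*$ and all $p$.

Pass to a subset of the values of $c$ on which the cells of $E(c)$ at all $g\in U$ are fixed. This costs a factor of at most $(C/\delta)^{k\theta m}$ in density. For small $\theta$, Lemma~\ref{lem:box} applies to the remaining set. For each $u$ and $p=\{i,j\}$, put $x=n_u(p)-t_u(p)$ and prescribe the distances
\[
h/2+2x,\qquad h/2+2x,\qquad h/2-2x
\]
in the three corresponding blocks, those of $\{i\}$, $\{j\}$ and $\{i,j\}$. These distances are even, and lie in $(h/4,3h/4)$ for small $\theta$. Take a box with these distances. In each block let $c_l$ take the first value of the box if $l$ belongs to the associated subset, and the second value otherwise. Then $(a_l,c_l)\in A$ for all $l$.

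Each pair is separated by $4k-6$ of the subsets in a given class, which contributes $(2k-3)h$ to $H_u$. The three corrections above add $4x$ to $H_u(p)$, and they cancel for every other pair. So~\eqref{eq:balance} holds.

It remains to construct the certificate. Solve the local system. Take $\ba_i=E(a_i)$ and $\bc_i=E(c_i)$, and take each other discrete unknown within $D$ of $L$ times the corresponding function. Then~\eqref{P1} and~\eqref{P2} are totally nonnegative.

Since $2^{-2^J}>\delta^2$, there are positive real numbers $s_0,\dots,s_J$ with
\[
s_0<\tfrac12,\qquad s_{l+1}<s_l^2,\qquad s_J>\delta^2.
\]
Choose $\varrho\in(0,\delta^2)$, depending only on $J$, such that positivity and these inequalities survive perturbations of size $\varrho$. For small $\theta$ we have $\varrho^{|U|}(2D)^{m-|U|}\ge D^m$. So Lemma~\ref{lem:approx}(i) gives $s_{p,l}\in\cO$ within $\varrho$ of $s_l$ on $U_p$, and within $2D$ of $4(N+1)^2L^2$ elsewhere. It also gives $\lambda_0\in\cO$ with $|\lambda_0|\le\varrho$ on $U$ and $|\lambda_0-L|\le2D$ elsewhere. Put $\lambda=\lambda_0^2$.

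On $U_p$ we have $|\ba_i-\ba_j|\le\delta$, $|\bc_i-\bc_j|\le\delta$ and $\lambda\le\delta^4$, so~\eqref{P3} and~\eqref{P4} are nonnegative there. Off $U_p$ they are nonnegative because the $s_{p,l}$ are large and $\bu_p$ rounds to $0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\subsection{Equations that display a certificate.}
Let $f$ run over the polynomials \eqref{P1}--\eqref{P4}. Consider vectors $W=(w,(q_f)_f,q_0)$, where each $q_f$ and $q_0$ has four entries. Let $k_1\le CJ$ be the length of $W$. Choose an integer $K\le CJ$ such that $K-|w|^2-\sum_ff(w)$ is totally positive whenever all entries of $w$ satisfy $\|\cdot\|\le C_1$.

Let $B$ be a number of the form $C^J$, to be specified in the proof of Lemma~\ref{lem:clique}. At least $(B/3D)^{3m}$ vectors $v\in\cO^3$ have all entries bounded by $B$ in the norm $\|\cdot\|$. For these vectors, $|v|^2$ takes at most $(9B^2)^m$ values. So some $R\in\cO$ with $\|R\|\le3B^2$ is the value of $|v|^2$ for at least $(B/243D^3)^m$ of them.

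Let $M\le C^J$ be a further bound, also specified there, with $M\ge(N+1)L$. Let $\cX$ be the set of triples
\[
X=(X_1,X_2,X_3)\in\cO_\delta^3\times\cO_\delta^{3\times3}\times\cO_\delta^{3\times k_1}
\]
whose $k_2=12+3k_1$ entries satisfy $\|\cdot\|\le M$. A \emph{vertex} is an element $((a,c),X)$ of $\cL\times\cX$. Its \emph{coordinates} are $E(a)$, $E(c)$ and the entries of $X$.

For two vertices $((a,c),X)$ and $((a',c'),X')$, put $Z=X-X'$ and
\[
W=(w,(q_f)_f,q_0)=Z_3^{\mathsf T}Z_1/|Z_1|^2 .
\]
Let $Z_\lambda$ be the column of $Z_3$ in the position of the unknown $\lambda$. Consider the equations
\begin{gather}
2|Z_2|^2+|Z_1|^4=4R\langle Z_1,Z_\lambda\rangle,\qquad |Z_3|^2=K|Z_1|^2,\label{E1}\\
f(w)=|q_f|^2\qquad\text{for all }f,\label{E2}\\
\prod_{i\ne j}\Bigl((E(a)-\ba_i)^2+(E(c)-\bc_i)^2+(E(a')-\ba_j)^2+(E(c')-\bc_j)^2\Bigr)=0.\label{E3}
\end{gather}
The product in~\eqref{E3} is over ordered pairs. Multiply~\eqref{E2} and~\eqref{E3} by a large constant power of $\prod_{\gamma\in\Gamma}\gamma(|Z_1|^2)$. All the equations then become polynomial equations over $\cO$, of degree at most $C$, in the coordinates of the two vertices and their $\Gamma$-conjugates. They are symmetric in the two vertices and hold identically when $Z=0$.

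\begin{lemma}\label{lem:valid}
Let $J$ be large. If two vertices with $X\ne X'$ satisfy \eqref{E1}--\eqref{E3}, then $w$ is a certificate. The labels of the two vertices are the $i$th and $j$th labels of its balanced data, for some $i\neq j$. For every $g\in U_{\{i,j\}}$, corresponding coordinates of the two vertices lie in the same cell at $g$.
\end{lemma}

\begin{proof}
The field $F$ is totally real, so by~\eqref{E1} the equality $Z_1=0$ would imply $Z=0$. Hence $W$ is defined, and $w$ is a certificate by~\eqref{E2}. One factor in~\eqref{E3} vanishes, which identifies the labels.

Since $\langle Z_1,Z_\lambda\rangle=\lambda|Z_1|^2$, equations~\eqref{E1} give, at every $g$,
\[
|Z_1|^2\le4R\lambda,\qquad|Z_2|^2\le2R\lambda|Z_1|^2,\qquad|Z_3|^2=K|Z_1|^2 .
\]
On $U_{\{i,j\}}$ we have $\lambda\le16\delta^4$ by Lemma~\ref{lem:sound}. Now $K$ and $\|R\|$ are at most $C^J$, while $1/\delta$ is doubly exponential in $J$. So all entries of $Z$ are at most $2\delta$ in absolute value on $U_{\{i,j\}}$. By Lemma~\ref{lem:sound} the same holds for $E(a)-E(a')$ and $E(c)-E(c')$. Different cells are at least $3\delta$ apart.
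\end{proof}

The solutions we need come in large families with all differences admissible.

\begin{lemma}\label{lem:clique}
The numbers $B,M\le C^J$ can be chosen so that the following holds. For every good tuple $\tau=(\omega_1,\dots,\omega_k)$ there is a set $\cY_\tau\subset\cO^{k_2}$, with entries satisfying $\|\cdot\|\le M$, such that
\begin{equation}\label{eq:large}
|\cY_\tau|\ge k\,4^m|\cL|^{k+1}(18D)^{k_2m}.
\end{equation}
Whenever $i\ne j$ and $X-X'$ is a nonzero element of $\cY_\tau-\cY_\tau$, the vertices $(\omega_i,X)$ and $(\omega_j,X')$ satisfy \eqref{E1}--\eqref{E3}, with $w$ equal to a fixed certificate showing that $\tau$ is good.
\end{lemma}

\begin{proof}
Fix such a certificate $w$. By Lemma~\ref{lem:squares}, extend it to $W$ with $|q_f|^2=f(w)$ and $|W|^2=K$. There is a nonzero $d\in\cO$ with $\|d\|\le C^J$ for which $dW$ is integral. The constant here does not depend on $B$.

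Among the vectors $v$ chosen above with $|v|^2=R$, keep those in the most popular residue class modulo $d$. Let $v_*$ be one of them. At least $(B/243D^3)^m\|d\|^{-3m}$ vectors remain, and this is at least the right side of~\eqref{eq:large} for a suitable $B=C^J$. Let $\cY_\tau$ consist of the points
\[
\bigl(\lambda_0v,\ \lambda_0^2\,vv^{\mathsf T},\ \lambda_0(v-v_*)W^{\mathsf T}\bigr).
\]
They are distinct and integral, and their entries are bounded by some $M\le C^J$.

Let $Z$ be the difference of the points given by $v\ne v'$, and put $t=\lambda\langle v,v'\rangle$. Then
\[
|Z_1|^2=2(R\lambda-t),\qquad|Z_2|^2=2(R^2\lambda^2-t^2),\qquad Z_3=Z_1W^{\mathsf T}.
\]
These identities give~\eqref{E1} and $Z_3^{\mathsf T}Z_1/|Z_1|^2=W$. Equations~\eqref{E2} and~\eqref{E3} follow from the choice of $W$.
\end{proof}

\subsection{The Euclidean embedding.}
The \emph{symbol} of a vertex at $g$ is the list of the indices of the cells containing its coordinates at the points $g\gamma$, $\gamma\in\Gamma$. All symbols belong to a set $\Omega$ whose size is bounded in terms of $P$ and $J$. We may assume that $|\Omega|$ does not depend on $m$.

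The $g$-conjugates of \eqref{E1}--\eqref{E3} are real polynomial equations in the values of the coordinates on $g\Gamma$. Call two symbols \emph{compatible at $g$} if these equations have a real solution with each variable in the prescribed cell. This relation is symmetric and reflexive.

Our polynomials have bounded degree, at most $CJ$ variables, and coefficients with $\|\cdot\|\le C^J$. So on the cube where all variables are bounded by $M+1$, their values and Lipschitz constants are at most some $H\le C^J$. Fix $J$ so large that Lemma~\ref{lem:valid} applies and $H^2\delta<1$.

Suppose the symbols of two vertices are compatible for at least half of the $g$. Then each polynomial takes a value in $\cO$ whose norm is at most $(H\delta)^{m/2}H^{m/2}<1$ in absolute value. By~\eqref{eq:product},
\begin{equation}\label{eq:robust}
\text{two vertices compatible at $m/2$ or more elements of $G$ satisfy \eqref{E1}--\eqref{E3}.}
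\end{equation}
Conversely, vertices satisfying the equations are compatible at every $g$.

Let $\kappa_g$ be the kernel on $\Omega$ that equals $1$ on the diagonal, $0$ on distinct compatible symbols, and $1/|\Omega|$ on incompatible ones. It is strictly diagonally dominant, so it is the Gram kernel of distinct unit vectors in $\R^\Omega$. Define $\alpha$ by
\begin{equation}\label{eq:alpha}
\alpha m+\frac{(2k-3)h}{4}\Bigl(\alpha+\sum_{u\in\cU}u\Bigr)=(\beta-1)m.
\end{equation}
Fix $\sigma$ so small that $\alpha\ge(\beta-1)/2$ and $r\sigma\le(\beta-1)/(4|\Omega|)$. Note that $\alpha\le\beta-1\le1$. Give each class $u\in\cU$ the weight $u$, and give the class $*$ the weight $\alpha$.

Map a vertex $((a,c),X)$ to the direct sum $\Phi$ of the following vectors:
\begin{itemize}
\item for each $g$, the unit vector representing $a(g)$ for the kernel $\kappa$, multiplied by $1/\sqrt2$;
\item for each $g$, the unit vector representing its symbol for the kernel $\kappa_g$, multiplied by $\sqrt{\alpha/2}$;
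\item for each block, its binary word in $c$, multiplied by half the square root of the weight of its class.
\end{itemize}
The dimension is at most $(|\Sigma|+|\Omega|+r)m$. The symbols determine $X$ by~\eqref{eq:product}, so vertices with different $X$ have different images.

For two vertices, let $T$ be the set of $g$ where their symbols are equal, and let $I$ be the number of $g$ where they are incompatible. The squared distance between their images is
\begin{equation}\label{eq:dist}
(1+\alpha)m-\sum_{u\in\cU}un_u-\alpha|T|-\frac{\alpha I}{|\Omega|}+\frac14\Bigl(\alpha H_*+\sum_{u\in\cU}uH_u\Bigr).
\end{equation}

\begin{proposition}\label{prop:dist}
If two vertices have $X\ne X'$, then their images are at distance at most $\sqrt{\beta m}$. If $\tau=(\omega_1,\dots,\omega_k)$ is good and $X^1,\dots,X^k\in\cX$ are distinct points of one translate of $\cY_\tau$, then the images of the vertices $(\omega_i,X^i)$ form a congruent copy of $\sqrt{\beta m}\,P$.
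\end{proposition}

\begin{proof}
If $I\ge m/2$, then~\eqref{eq:dist} is at most $\beta m-\alpha m/(2|\Omega|)+rh\le\beta m$, by the choice of $\sigma$.

Otherwise \eqref{eq:robust} and Lemma~\ref{lem:valid} apply. The two labels form a pair $p$ in balanced data, and $T\supset\{g:g\Gamma\subset U_p\}$, so that $|T|\ge n_*(p)$. Substitute~\eqref{eq:balance} and~\eqref{eq:alpha} in~\eqref{eq:dist}, and use
\[
\sum_{u\in\cU}ut_u(p)=(1-\eta)mQ_p=\beta m(1-\ell_p).
\]
The squared distance becomes
\begin{equation}\label{eq:final}
\beta m\,\ell_p-\alpha\bigl(|T|-n_*(p)\bigr)-\alpha I/|\Omega|,
\end{equation}
which is at most $\beta m$.

For the second statement take $p=\{i,j\}$. By Lemma~\ref{lem:clique}, the equations hold with the certificate of $\tau$, and the factor of~\eqref{E3} indexed by $(i,j)$ vanishes. So $I=0$, and~\eqref{eq:final} applies with this $p$. If $g\in T$, then $E(a_i)$ and $E(a_j)$ lie in the same cells throughout $g\Gamma$, which for a good tuple means that $g\Gamma\subset U_p$. Thus $|T|=n_*(p)$, and the squared distance is exactly $\beta m\,\ell_p$.
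\end{proof}

\subsection{Choosing the vertices.}
Proposition~\ref{prop:dist} says nothing about vertices with the same $X$. We therefore keep one vertex for each $X$. Choose labels $\omega(X)\in\cL$ independently for $X\in\cX$, according to the measure on $\cL$. Let $\mu=e^{-\eps m}$ be given by Proposition~\ref{prop:good}. We show that for some choice of the labels,
\begin{equation}\label{eq:goal}
\parbox{0.8\textwidth}{every $A\subset\cX$ with $|A|\ge6\mu|\cX|$ contains points $X^1,\dots,X^k$ such that $\tau=(\omega(X^1),\dots,\omega(X^k))$ is good and the points lie in one translate of $\cY_\tau$.}
\end{equation}
The argument is a variant of the container method of Kleitman and Winston~\cite{KW}.

Let $\cZ$ be the set of points of $\cO^{k_2}$ with entries satisfying $\|\cdot\|\le2M$. Our counting estimates give $|\cZ|\le(18D)^{k_2m}|\cX|$. A \emph{line of type $\tau$} is a set $z+\cY_\tau$, indexed by $z\in\cZ$. Each $X\in\cX$ lies on exactly $|\cY_\tau|$ lines of type $\tau$.

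Given a labelled subset $A_0\subset\cX$, say that a line is \emph{marked for $\omega$} if it contains a point of $A_0$ with label $\omega$. The \emph{container} of $A_0$ is the set of all $(\omega,X)\in\cL\times\cX$ such that, for each good $\tau$, less than a $1/k$ fraction of the lines of type $\tau$ through $X$ are unmarked for $\omega$.

Given $A\subset\cX$, build $A_0\subset A$ as follows. Start with the empty set, and add points $X\in A$ one at a time as long as some $(\omega(X),X)$ is outside the current container. Each step marks at least $\min_\tau|\cY_\tau|/k$ new triples consisting of a type, a line and a label. There are at most $|\cL|^{k+1}|\cZ|$ such triples. By~\eqref{eq:large}, the process stops with $|A_0|\le4^{-m}|\cX|$. The final container includes $(\omega(X),X)$ for every $X\in A$.

Since $|\cX|\ge4^m$, the number of labelled sets of size at most $4^{-m}|\cX|$ is at most
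\[
(e4^m|\cL|)^{4^{-m}|\cX|}=2^{o(\mu|\cX|)}.
\]
Give $\cX$ the uniform measure. By Chernoff's bound, a fixed subset of $\cL\times\cX$ of measure less than $\mu$ contains at least $6\mu|\cX|$ of the points $(\omega(X),X)$ with probability at most $2^{-6\mu|\cX|}$. So for large $m$ we can fix the labels so that this happens for none of the containers of measure less than $\mu$.

Now let $|A|\ge6\mu|\cX|$. The container built from $A$ has measure at least $\mu$. Hence for some $X$ its slice in $\cL$ has measure at least $\mu$. By Proposition~\ref{prop:good}, this slice contains a good tuple $\tau=(\omega_1,\dots,\omega_k)$. For each $i$, less than a $1/k$ fraction of the lines of type $\tau$ through $X$ are unmarked for $\omega_i$. So one of these lines is marked for all the $\omega_i$. The points of $A_0$ that mark it are distinct, since their labels are distinct. This proves~\eqref{eq:goal}.

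Finally, let
\[
S=\bigl\{(\beta m)^{-1/2}\,\Phi(\omega(X),X):X\in\cX\bigr\}.
\]
Then $|S|=|\cX|$. By Proposition~\ref{prop:dist} and~\eqref{eq:goal}, every subset of $S$ with at least $6e^{-\eps m}|S|$ points contains a congruent copy of $P$, and $S$ has diameter $1$. The dimension is at most $C_2m$, where $C_2$ and $\eps$ depend only on $P$.

Given a large $n$, take the largest $m=4^\nu$ with $C_2m\le n$. Then $m>n/(4C_2)$, and Theorem~\ref{thm:main} follows with $c=\exp(\eps/(5C_2))$. \qed

\section{Discussion and remarks}\label{sec:remarks}

Corollary~\ref{cor:ramsey} leaves open the simplices whose circumradius is exactly $1/\sqrt2$ times the diameter, such as triangles with an angle of $135^\circ$. For them the vectors in the proof of Lemma~\ref{lem:model} are linearly dependent. We then cannot take $\beta>1$, and by~\eqref{eq:alpha} it is the difference $\beta-1$ that pays for the extra coordinates. Affinely dependent configurations are outside the method for the same reason.

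The constant $c$ is extremely close to $1$, even for a segment. The tests have alphabets of doubly exponential size in $J$, and a colouring can gain by prescribing a correspondingly small fraction of the symbols. Determining the best $c$ would need a different construction.

The theorem gives lower bounds only, and it does not decide Hadwiger's conjecture for any new class of bodies. Its consequence for covering problems is Corollary~\ref{cor:width}. The exponential obstruction for bodies of constant width, known for smaller homothets~\cite{ABP}, persists for all covering sets that merely avoid one prescribed simplex below the threshold.

\end{document}
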